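\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
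\DeclareMathOperator{\diag}{diag}
\newcommand{\tw}[1]{{}^{#1}\!}
\let\eps=\epsilon
\let\nor=\unlhd
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}\ }

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{THEOREM A}
\newtheorem*{thmB}{THEOREM B}
\newtheorem*{thmC}{THEOREM C}
\newtheorem*{corA}{COROLLARY}
\numberwithin{equation}{section}

\begin{document}

\title[A shorter proof of Brauer's Height Zero Conjecture]
{A shorter proof of Brauer's Height Zero Conjecture for odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a shorter proof of the theorem of Malle, Navarro, Schaeffer Fry and
Tiep that, for odd $p$, a $p$-block whose irreducible characters all have
height zero has abelian defect groups.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
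\section{Introduction}

Let $B$ be a $p$-block of a finite group $G$ with defect group $D$. The degree
of any $\chi\in\Irr(B)$ has $p$-part $|G:D|_p\,p^h$ for some $h\ge0$, the
\emph{height} of $\chi$. Brauer's Height Zero Conjecture (BHZ), which dates
from 1955 \cite{Br}, says that all these heights vanish exactly when $D$ is
abelian.

Kessar and Malle \cite{KM13} showed that abelian defect forces height zero.
Gluck and Wolf \cite{GW} obtained the converse for $p$-solvable groups, and
Navarro and Tiep \cite{NT} extended the underlying theorem on relative degrees
to all finite groups. Quasi-simple groups were treated in \cite{KM17}. Murai
\cite{Mu12} and Navarro--Sp\"ath \cite{NS} reduced the general case to other
conjectures, and Ruhstorfer \cite{Ru} completed the latter route for $p=2$. The
odd primes were settled by Malle, Navarro, Schaeffer Fry and Tiep \cite{MNST}.
Here we give a new proof of their theorem.

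\begin{thmA}
 Let $p$ be an odd prime. If every irreducible character in a $p$-block $B$ of
 a finite group has height zero, then the defect groups of $B$ are abelian.
\end{thmA}

Together with \cite{KM13} and \cite{Ru}, this yields:

\begin{corA}
 BHZ is true for all finite groups and all primes.
\end{corA}

The only earlier proof of Theorem~A that we know is the one in \cite{MNST}.
Like that proof, ours starts from \cite{NT}, \cite{KM17} and a theorem on
permutation groups from \cite{GLPST}, so it depends on the classification of
finite simple groups. What we simplify is the passage from these results to
Theorem~A. No result of \cite{MNST} is used.

A block is \emph{quasi-primitive} if it covers just one block of each normal
subgroup. A short reduction leads to the following situation.
\begin{enumerate}
 \item[$(*)$] \emph{The prime $p$ is odd, $G=\bO^{p'}(G)$, $\bF(G)=\bZ(G)$ is a
 $p'$-group, and $G$ permutes its components $S_1,\dots,S_n$ transitively,
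 where $n\ge1$. Moreover $B$ is a quasi-primitive $p$-block of $G$ with defect
 group $D$, and all characters in $\Irr(B)$ have height zero.}
\end{enumerate}

Two problems remain. The first is to show that $n=1$. For this, \cite{MNST}
proves that a non-cyclic block of a quasi-simple group with more than one
character degree meets at least three orbits of the automorphism group. That
case analysis is the longest part of their paper, and cyclic blocks require in
addition the inductive Alperin--McKay condition. We avoid both. Two orbits
exist for trivial reasons. If there are only two, we carry a long cycle of
components up a chief series by a fixed point lemma for affine actions, and
arrive at a character of positive height.

\begin{thmB}
 Assume $(*)$. If the block of $\bF^*(G)$ covered by $B$ has abelian defect
 groups and is not nilpotent, then $n=1$.
\end{thmB}

The second problem is that of outer automorphisms of a single component.

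\begin{thmC}
 Assume $(*)$ with $n=1$ and $S:=S_1<G$. Suppose that $[D,D]\le S$ and that
 $D\cap N$ is abelian for every proper normal subgroup $N$ of $G$. If $S$ has
 type $E_6$ or $\tw2E_6$, suppose also that Theorem~{\rm A} holds for groups of
 order less than $|G:\bZ(G)|$. Then $D$ is abelian.
\end{thmC}

At the corresponding point, \cite{MNST} uses the parametrisation of blocks by
$e$-cuspidal pairs to find Lusztig series moved by an automorphism. We work in
the defect group instead. If $D$ is not abelian, an elementary lemma shows that
$D\cap S$ has an elementary abelian direct factor of rank at least two. But if
$S$ has a field automorphism of order $p$, then its tori supply enough $p$th
roots to exclude this factor. The same lemma makes the concluding extendibility
argument of \cite{MNST} unnecessary.

Several ideas are borrowed. The colouring argument in
Section~\ref{sec:B} is that of \cite[\S3]{GLPST} and \cite[Thm~2.1 and
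Step~8]{MNST}. The aim of finding a character with a large stabiliser goes back
to \cite{GW,NT}, and affine actions on sets of characters are a familiar tool
in such questions. Proposition~\ref{quot} is a variant of arguments in
\cite{Mu12,Ri}. Proposition~\ref{typeA}(a) is essentially in \cite{BE}. Our
treatment of diagonal automorphisms, and Steps 1, 2, 4 and~5 of the reduction,
follow \cite{MNST}.

Section~\ref{sec:prelim} states the general results we quote and proves some
lemmas. Theorems~B and~C are proved in Sections~\ref{sec:B} and~\ref{sec:C},
and Theorem~A in Section~\ref{sec:A}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary results}\label{sec:prelim}

From now on $p$ is odd and blocks are $p$-blocks. We use basic block theory as
in \cite{N,L}, and the facts on outer automorphisms, Schur multipliers and
$p$-ranks of simple groups collected in \cite{GLS}.

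\begin{thm}\label{inputs}
 The following hold.
 \begin{enumerate}[\rm(a)]
 \item {\rm\cite[Main Theorem]{KM17}} BHZ holds for quasi-simple groups.
 \item {\rm\cite[Thm~A]{NT}} If $Z\nor G$, $\lambda\in\Irr(Z)$, and
  $p\nmid\chi(1)/\lambda(1)$ for all $\chi\in\Irr(G|\lambda)$, then $G/Z$ has
  abelian Sylow $p$-subgroups.
 \item {\rm\cite[Thm~2]{GLPST}} Let $H\le\fS_n$ be primitive of order divisible
  by $p$, with all orbits on subsets of $p'$-length. Then either $H\ge\fA_n$
  and $n\ge2p-1$, or $(n,p)=(8,3)$ and $H$ is $\mathrm{AGL}_3(2)$ or
  $\mathrm{A\Gamma L}_1(8)$.
 \end{enumerate}
\end{thm}

\begin{thm}\label{cliff}
 Let $N\nor G$, and let $B$ be a block of $G$ with defect group $D$ covering a
 $G$-invariant block $b$ of $N$.
 \begin{enumerate}[\rm(a)]
 \item {\rm\cite[Thms~9.17, 9.26]{N}} $D\cap N$ is a defect group of $b$. If
  $B$ is the only block covering $b$, then $p\nmid|G:DN|$.
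 \item {\rm\cite[Lemma~2.2]{Mu96}, \cite[Thm~4.4]{Mu94}} If $\theta\in\Irr(b)$
  lies under a height zero character of $B$, then $\theta$ has height zero and
  extends to $ND^g$ for some $g\in G$.
 \item {\rm\cite{KP}, \cite[\S8.12]{L}} If $b$ is nilpotent, then some finite
  group with a central $p'$-subgroup of index $|G:N||D\cap N|$ has a block with
  defect group isomorphic to $D$ and with the same character heights as $B$.
 \item {\rm\cite{Da}, \cite[Thm~3.5]{Mu13}, \cite{Ku}} Let $G[b]\nor G$ consist
  of the elements inducing inner automorphisms of the block algebra of $b$.
  Each block of $G[b]$ covering $b$ is covered by only one block of $G$. If
  $G=G[b]$ and $p\nmid|G:N|$, then lying over defines a bijection
  $\Irr(B)\to\Irr(b)$.
 \end{enumerate}
\end{thm}

Recall also that a block with abelian defect group and trivial inertial
quotient is nilpotent \cite{BP}. For a central product, defect groups are
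products of defect groups of the factors, and a block is nilpotent if and only
if its factors are \cite[Lemma~7.5]{Sa}.

\begin{lem}\label{columns}
 Let $N\nor G$ and let $b$ be a $G$-invariant block of $N$ with maximal Brauer
 pair $(P,e)$.
 \begin{enumerate}[\rm(a)]
 \item The number of $G$-orbits on $\Irr(b)$ is at least the number of
  different orders of elements of $P$.
 \item If $P$ is abelian and $G$ fixes every character in $\Irr(b)$, then
  $\bN_G(P,e)$ and $\bN_N(P,e)$ have the same orbits on $P$.
 \item $\Irr(b)$ contains a $p$-rational character.
 \end{enumerate}
\end{lem}

\begin{proof}
The generalised decomposition matrix of $b$ is invertible. Its rows are indexed
by $\Irr(b)$, and its columns by the $N$-classes of triples $(u,e_u,\varphi)$,
with $(u,e_u)$ a $b$-subsection and $\varphi\in\IBr(e_u)$. By Brauer's
permutation lemma, $G$ has the same permutation character on rows and columns.
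Every $u\in P$ occurs in a triple, which gives~(a). In~(b), $G$ fixes every
column, and the classes of subsections correspond to the $\bN_N(P,e)$-orbits
on $P$. For~(c), apply the permutation lemma to a generator of the cyclic group
$\mathrm{Gal}(\mathbb{Q}_{|N|}/\mathbb{Q}_{|N|_{p'}})$. It acts on columns by
replacing $u$ by a power, so it fixes those with $u=1$.
\end{proof}

\begin{prop}\label{quot}
 Let $B$ be a block of $G$ with defect group $D$ whose characters all have
 height zero, and let $N\nor G$. Then some finite group $T^*$ with a central
 $p'$-subgroup of index at most $|G:N|$ has a block $B^*$ whose characters all
 have height zero and whose defect groups contain a copy of $DN/N$.
\end{prop}

\begin{proof}
By Lemma~\ref{columns}(c), choose a $p$-rational $\theta$ in a block of $N$
covered by $B$, and put $T=G_\theta$. By \cite[Thm~6.30]{Is}, $\theta$ extends
to the preimage of a Sylow $p$-subgroup of $T/N$. So its class in
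$H^2(T/N,\mathbb{C}^\times)$ has $p'$-order. Hence there is a central extension
$\hat T$ of $T$ by a $p'$-group $Z^*$, containing $N\times Z^*$ with
$N\nor\hat T$, such that $\theta$ has an extension $\hat\theta$ to $\hat T$.
Let $\lambda\in\Irr(Z^*)$ lie under $\hat\theta$ and put $T^*=\hat T/N$. Then
$\psi\mapsto\chi_\psi:=(\hat\theta\psi)^G$ is a bijection
$\Irr(T^*|\lambda^{-1})\to\Irr(G|\theta)$.

If $\psi$ and $\psi'$ share a Brauer constituent, then so do $\chi_\psi$ and
$\chi_{\psi'}$. Thus some block $B^*$ of $T^*$ is mapped entirely into $B$. Its
character degrees all have the same $p$-part, so all heights in $B^*$ are zero.

Let $D^*$ be a defect group of $B^*$ and $U/N\cong D^*$ its image in $T/N$. A
lattice affording $\psi\in\Irr(B^*)$ is relatively $D^*$-projective. Tensoring
and inducing, we see that $\chi_\psi$ is afforded by a relatively
$U$-projective lattice. As $\chi_\psi$ has height zero, this lattice has
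vertex $D$. So a conjugate of $D$ lies in $U$.
\end{proof}

The next lemma is the basis of Theorem~C.

\begin{lem}\label{factor}
 Let $P$ be an abelian $p$-group and $A=E\rtimes\langle x\rangle\le\Aut(P)$,
 where $E$ is a $p'$-group and $x$ has order $p$. Suppose that all $A$-orbits
 on $P$ have $p'$-length. Put $X=[E,x]$. Then $V=[P,X]$ is elementary abelian
 and $x$ acts non-trivially on it. In particular $|V|\ge p^2$.
\end{lem}

\begin{proof}
We have $P=V\times\bC_P(X)$, and $X\langle x\rangle$ is the normal closure of
$x$ in $A$. Each element of $P$ is fixed by a conjugate of $x$. So $x$
centralises $\bC_P(X)$, and therefore not $V$.

Suppose that $W:=\Omega_1(V^p)\ne1$. As $W$ is $A$-invariant and $[W,X]\ne1$,
we have $[W,x]\ne1$. Choose $1\ne v\in[W,x]$ fixed by $x$. Then
$A_v=E_v\langle x\rangle$ preserves the decomposition $P=C\times[P,E_v]$, where
$C=\bC_P(E_v)$. Projecting to $C$, we find that $v\in[\Omega_1(C),x]$ and that
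$v$ has a $p$th root in $C$. For any such root $w$ we have
$E_v\le A_w\le A_v$, and $p$ divides $|A_w|$. So $x$ fixes $w$. These roots
form a coset of $\Omega_1(C)$. Thus $x$ centralises $\Omega_1(C)$ and $v=1$, a
contradiction.
\end{proof}

Both Theorems~B and~C need a fact about linear and unitary groups. As usual
$\eps=\pm1$, and $\GL_m(-q)$ is the unitary group. A block of a finite
reductive group in characteristic other than $p$ has \emph{label} $s$ if it
lies in $\cE_p(\,\cdot\,,s)$, where $s$ is a semisimple $p'$-element of the
dual group. By Fong and Srinivasan \cite[Thms~(3C), (7A)]{FS}:
\begin{enumerate}
 \item[(FS)] If $p\mid q-\eps$, then $\GL_m(\eps q)$ has just one block with a
 given label $s$, and a Sylow $p$-subgroup of the centraliser
 $C(s)=\prod_i\GL_{m_i}((\eps q)^{d_i})$ is a defect group of it.
\end{enumerate}

\begin{prop}\label{typeA}
 Let $S$ be a quasi-simple central quotient of $\SL_m(\eps q)$ with
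 $p\nmid q|\bZ(S)|$, and let $b$ be a block of $S$ with abelian defect group
 $R$. Let $\hat b$ be the block of $\SL_m(\eps q)$ dominating $b$, and
 $\tilde b$ a block of $\tilde G=\GL_m(\eps q)$ covering $\hat b$.
 \begin{enumerate}[\rm(a)]
 \item Either $\tilde b$ has abelian defect groups, or $p=(q-\eps)_3=3$ and
  $\tilde b$ contains two characters of different heights that are trivial on
  $\bZ(\tilde G)_3$.
 \item Suppose that $p^2\mid q^{p-1}-1$. If $X\le\Aut(R)$ is a $p'$-group
  induced by elements of $\tilde G$, and $[R,X]$ is elementary abelian, then
  $X=1$.
 \end{enumerate}
\end{prop}

\begin{proof}
Choose defect groups $\tilde R$ of $\tilde b$ and
$\hat R=\tilde R\cap\SL_m(\eps q)$ of $\hat b$ such that $\hat R$ maps onto
$R$. Then $[\hat R,\hat R]$ consists of scalars.

(a) Suppose that $\tilde R$ is not abelian. Then $p\mid q-\eps$, as otherwise
$\tilde R\cong R$, and in (FS) we have, say, $m_1\ge p$. We may assume that
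$\tilde R$ contains a $p$-cycle on the first $p$ coordinates of $C(s)$ and the
element $\diag(\zeta,\zeta^{-1},1,\dots,1)$, where $\zeta$ has order
$((\eps q)^{d_1}-1)_p$. Both lie in $\hat R$. Up to order and inversion, their
commutator has entries $\zeta^{-1},\zeta^2,\zeta^{-1},1,\dots,1$. Since it is
scalar, $p=3$, $\zeta^3=1$ and $C(s)=\GL_3((\eps q)^{d_1})$.

Put $t=\diag(1,\zeta,\zeta^2)$. The semisimple characters in
$\cE(\tilde G,s)$ and $\cE(\tilde G,st)$ lie in $\tilde b$. They are trivial on
$\bZ(\tilde G)_3$ because $\det t=1$. The ratio of their degrees has $3$-part
$|C(s):C(st)|_3=3$.

(b) By (a), $\hat R$ is abelian. We can lift $X$ to a $p'$-group of
automorphisms of $\hat R$ induced by $\bN_{\tilde G}(\hat R)$, and then
$[\hat R,X]\cong[R,X]$. Let $A$ be the Sylow $p$-subgroup of the centre of
$\bC_{\tilde G}(\hat R)$. This centre is a product of cyclic groups of orders
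$|(\eps q)^d-1|$, so by hypothesis every element of $\Omega_1(A)$ is a $p$th
power in $A$. Also $A\cap\SL_m(\eps q)=\hat R$, since defect groups are
radical. Define
$$\delta\colon\Omega_1(\hat R)\to\det(A)/\det(\Omega_1(A)),\qquad
  v^p\mapsto\det v\quad(v\in A).$$
This homomorphism is constant on $X$-orbits, so it is trivial on
$[\hat R,X]=[\hat R,X,X]$. Its kernel consists of $p$th powers of elements of
$\hat R$. As $[\hat R,X]$ is an elementary abelian direct factor of $\hat R$,
it must be trivial.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Orbits of characters over a product of components}\label{sec:B}

\subsection{Two lemmas}

\begin{lem}\label{fix}
 Let $\Gamma$ be a finite group acting on $\{1,\dots,n\}$ with kernel
 $\Gamma_0$ and image $L$. Let $y\in[L,L]$ have the same orbits as $L$. Let $r$
 be a prime, and let $\Gamma$ act on a finite affine space $\cT$ over $\FF_r$
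 with translation module $W$. Assume one of the following:
 \begin{enumerate}[\rm(1)]
 \item $r$ does not divide the order of $y$; or
 \item $W$ is a quotient of a module $U=U_1\oplus\dots\oplus U_n$, where the
  $U_i$ are lines permuted by $\Gamma$ as their indices are, and every $U_i$
  centralised by $\Gamma_0$ is centralised by the stabiliser of $i$ in
  $\Gamma$.
 \end{enumerate}
 Then some preimage of $y$ in $\Gamma$ fixes a point of $\cT$.
\end{lem}

\begin{proof}
An $r'$-group acting on $\cT$ fixes the barycentre of any orbit. This
settles~(1), since there $y$ has a preimage of $r'$-order.

In~(2), we may factor out from $\cT$ the translations induced by $\Gamma_0$.
Since $\Gamma_0$ acts diagonally on $U$, it then acts on $\cT$ as an
$r'$-group. Replace $\cT$, $W$ and $U$ by their $\Gamma_0$-fixed points. Now
$L$ acts, and $W$ is a quotient of a permutation module on which $y$ and $L$
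have the same orbits. Hence $[W,y]=[W,L]$. The group $L$ acts on $\cT/[W,L]$ by
translations, so $y\in[L,L]$ acts trivially there. Given $t\in\cT$, we can
therefore write $t^y-t=w^y-w$ with $w\in W$, and $y$ fixes $t-w$.
\end{proof}

\begin{lem}\label{out}
 Let $\bar S$ be a non-abelian simple group and $H\le\Out(\bar S)$.
 \begin{enumerate}[\rm(a)]
 \item $H$ is solvable, and its chief factors of odd order are cyclic.
 \item Every prime divisor of $|H:\bO_{p'}(H)|$ divides $p(p-1)$.
 \item If a $3$-element of $H$ acts non-trivially on a chief factor of order
  $7$, then $\bar S=\PSL_m(\eps q)$, where $7\mid m$ and $q$ is a cube.
 \end{enumerate}
\end{lem}

\begin{proof}
If $\Out(\bar S)$ is not a $2$-group, then $\bar S$ is of Lie type and
$\Out(\bar S)=O\rtimes\Phi$, with $O$ the group of diagonal automorphisms
\cite[Thm~2.5.12]{GLS}. Here $O$ is cyclic or a four-group, and $\Phi$ is
abelian except in type $D_4$, where $\Out(\bar S)$ embeds in the product of
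$\fS_4$ and a cyclic group. That exception is clear. Otherwise (a) is
immediate, and (b) holds because the centraliser of the cyclic group
$\bO_p(O)$ has a normal $p$-complement. In (c) we need $7\mid|O|$ and
$3\mid|\Phi|$.
\end{proof}

\subsection{Proof of Theorem B}
Suppose that $n>1$. Put $M=\bF^*(G)$, $K=\bigcap_i\bN_G(S_i)$ and
$\bar G=G/K\le\fS_n$. For $N\nor G$ let $b_N$ be the block of $N$ covered by
$B$. The block algebra of $b:=b_M$ is the tensor product of those of blocks
$b_i$ of the $S_i$, so $\Irr(b)=\prod_i\Omega_i$ with $\Omega_i=\Irr(b_i)$.
The group
$$H^i:=\bN_G(S_i)/S_i\bC_G(S_i)\le\Out(S_i/\bZ(S_i))$$
acts on $\Omega_i$. As $\bC_G(M)\le M$, the group $K/M$ embeds in
$\prod_iH^i$. Since $b_1$ is not nilpotent, its defect group $R$ is
non-trivial, and $H^1$ has at least two orbits on $\Omega_1$ by
Lemma~\ref{columns}(a).

\smallskip
(i) \emph{Relative degrees.}
The group $G[b]$ fixes every character of $b$, and each $|\Omega_i|\ge2$, so
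$G[b]\le K$. By Theorem~\ref{cliff}(d), $B$ is the only block covering $b_K$.
Thus $|G:D|_p=|K:D\cap K|_p$, and the height zero hypothesis gives
\begin{equation}\label{rel}
 p\nmid\chi(1)/\eta(1)\quad\text{for all }\eta\in\Irr(b_K)\text{ and }
 \chi\in\Irr(G|\eta).
\end{equation}
For an element $\xi$ of a $G$-set, write $\bar G_\xi=G_\xi K/K$. By
\eqref{rel}, $p\nmid|\bar G:\bar G_\eta|$. If $N\nor G$, $N\le K$ and
$\psi\in\Irr(b_N)$ lies under $\eta$, then $G_\eta\le KG_\psi$. So $\bar G_\psi$
has $p'$-index in $\bar G$ as well.

\smallskip
(ii) \emph{Colourings.}
Call the $G$-orbits on $\bigsqcup_i\Omega_i$ \emph{colours}. They correspond to
the $H^1$-orbits on $\Omega_1$. Every colouring of $\{1,\dots,n\}$ comes from a
character of $b$, so by (i) its stabiliser in $\bar G$ has $p'$-index.

Choose a $\bar G$-invariant partition of $\{1,\dots,n\}$ into $k>1$ parts that
are permuted primitively. The induced group has order divisible by $p$, as
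$G=\bO^{p'}(G)$. Using two colours, we see that it is one of the groups in
Theorem~\ref{inputs}(c). In each of these groups, the joint stabiliser of three
disjoint sets of sizes $1$, $p-1$ and $k-p$ has index divisible by $p$. Indeed,
the index is $p\binom kp$ for $\fA_k$, and in the two affine groups an element
of order~$3$ fixes only two points. If there were a third colour, or if the
parts were not singletons, a colouring could distinguish three such sets of
parts. (In the second case, use both colours within each part of the third
set.)

Hence $\bar G$ is itself $\fA_n$ or one of the two affine groups, and there are
exactly two colours. By Lemma~\ref{columns}(a), $R$ is elementary abelian. We
deduce:
\begin{equation}\label{seven}
 \text{if $p=3$, every $3$-element of $H^1$ centralises every chief factor of
 order $7$.}
\end{equation}
Otherwise, by Lemma~\ref{out}(c), $S_1$ is a quotient of $\SL_m(\eps q)$ with
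$m\ge7$ and $q$ a cube. If $3\mid q$, then $R$ is a non-abelian Sylow subgroup
by \cite{Hu}, which is not the case. So $9\mid q^2-1$. By
Proposition~\ref{typeA}(b) the inertial quotient of $b_1$ is trivial. Then
$b_1$ is nilpotent, a contradiction.

\smallskip
(iii) \emph{Large subgroups.}
If $\bar G=\fA_n$, fix a set $\Delta$ of $2p-1$ points and let $L$ be the
alternating group on $\Delta$. In the affine cases, fix a set $\Delta$ of $7$
points and a subgroup $L$ of order $21$ in its stabiliser; this stabiliser is
$L$ or $\GL_3(2)$. In either case let $y\in L$ be a cycle with support
$\Delta$. Then $y\in[L,L]$, and $|\Delta|$ is prime to $p(p-1)$.

Every subgroup of $\Stab_{\bar G}(\Delta)$ that has $p'$-index and contains $y$
also contains $L$. In the affine cases this is because its order is divisible
by $21$. In the alternating case, its intersection with the normal subgroup $L$
contains $y$ and a $p$-cycle. As $p>|\Delta|/2$, this intersection is primitive
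on $\Delta$, and so equals $L$ by Jordan's theorem.

\smallskip
(iv) \emph{A tower of $G$-sets.}
Let $I\nor H^1$ be the image of $\bN_G(S_1)[b_1]$. Choose a chief series
$H^1=H^1_0>\dots>H^1_t=1$ through $H^1_a=\bO_{p'}(H^1)$ and
$H^1_c=I\cap H^1_a$. Conjugation transports it to a well-defined series of
each $H^i$. Put
$$V_j=\prod_iH^i_j/H^i_{j+1},\qquad \cX_j=\prod_i\Omega_i/H^i_j,\qquad
  K_j/M=(K/M)\cap\prod_iH^i_j,$$
where $\Omega_i/H^i_j$ is the set of orbits. Consider the sequence of $G$-sets
$$\cX_0,\ \cX_1,\ \dots,\ \cX_t=\Irr(b_{K_t}),\ \Irr(b_{K_{t-1}}),\ \dots,\
  \Irr(b_{K_0})=\Irr(b_K).$$
For every element $\xi$ of these sets, $\bar G_\xi$ has $p'$-index by (i).
Call $\xi$ \emph{good} if $y\in\bar G_\xi\le\Stab_{\bar G}(\Delta)$. In that
case $L\le\bar G_\xi$ by (iii). The set $\cX_0$ consists of the colourings, and
one having $\Delta$ as a colour class is good. We claim that over every good
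$\xi$ lies a good element of the next set.

Let $\cT$ be the set of elements of the next set lying over $\xi$, and let
$\Gamma$ be the preimage of $L$ in $G_\xi$. Each $\xi'\in\cT$ satisfies
$\bar G_{\xi'}\le\bar G_\xi$. So it suffices to check that Lemma~\ref{fix}
applies to $\Gamma$ and $\cT$. Let $V_j$ be the layer involved, an elementary
abelian $r$-group.

If $\xi\in\cX_j$ with $j<t$, then $\cT$ is an orbit of $V_j$. So it is an
affine space whose translation module is a quotient of $V_j$.

If $\xi\in\Irr(b_{K_{j+1}})$, then $\Irr(K_j|\xi)$ is a single orbit under
multiplication by $\Irr(K_j/K_{j+1})$, which is a quotient of $\Irr(V_j)$. So
$\cT$ is an orbit of the subgroup fixing $b_{K_j}$, and is again an affine
space over $\FF_r$. Now a tensor product of automorphisms of the block algebras
of the $b_i$ is inner if and only if each factor is, by the Krull--Schmidt
theorem for the associated bimodules. Hence $K_a[b]=K_c$. There are three
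cases.
\begin{itemize}
 \item If $j\ge c$, then $\cT$ is a single point by Theorem~\ref{cliff}(d).
 \item If $a\le j<c$, then $\cT=\Irr(K_j|\xi)$ by Theorem~\ref{cliff}(d), so
  the translation module is a quotient of $\Irr(V_j)$.
 \item If $j<a$, then $r\nmid|\Delta|$ by Lemma~\ref{out}(b).
\end{itemize}

If $r\nmid|\Delta|$, condition (1) of Lemma~\ref{fix} holds. We may therefore
assume that $r$ divides $|\Delta|$ and that the translation module is a
quotient of $U=V_j$ or $U=\Irr(V_j)$. As $r$ is odd, the $n$ summands $U_i$ are
lines by Lemma~\ref{out}(a). If $\Gamma_0$ centralises $U_i$, then the
stabiliser of $i$ acts on $U_i$ through a homomorphism $L_i\to\FF_r^\times$.
In the alternating case this is trivial, since $L_i$ is perfect or
$(L_i,r)=(\fA_4,5)$. In the affine cases its image is a $3$-group, so it is
trivial by \eqref{seven}. Thus condition (2) holds, and the claim follows.

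\smallskip
(v) \emph{Conclusion.}
We have obtained a good $\eta\in\Irr(b_K)$. In the alternating case
$L\nor G_\eta/K$. In the affine cases $G_\eta/K$ is $L$ or $\GL_3(2)$. By
Clifford theory, \eqref{rel} is contradicted once we know that every complex
twisted group algebra of $L$, and of $\GL_3(2)$ if $p=3$, has a simple module
of dimension divisible by $p$.

The non-abelian group of order $21$ has trivial multiplier and a character of
degree~$3$. The covering group $\SL_2(7)$ of $\GL_3(2)$ has both faithful and
non-faithful characters of degree $6$. Finally, $\fA_{2p-1}$ has multiplier of
order $2$, and it is enough to look at $\fS_{2p-1}$. There the hook
$(p,1^{p-1})$ and the strict partition $(p+h,h)$, with $h=(p-1)/2$, label an
ordinary and a spin character of degrees
$$\binom{2p-2}{p-1}\qquad\text{and}\qquad
  2^{p-2}\binom{2p-1}{h}\frac{p}{2p-1}.$$
Both are divisible by $p$. \qed

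%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Invariant characters and defect groups}\label{sec:C}

\subsection{Roots in defect groups}
Let $\bG$ be a connected reductive group with a Frobenius endomorphism $F$
defining an $\FF_q$-structure, where $p\nmid q$. A block of $\bG^F$ with label
$s$ is \emph{quasi-isolated} if $\bC_{\bG^*}(s)$ lies in no proper Levi
subgroup. We count $\tw3D_4$ among the exceptional types, and quote the
following.
\begin{enumerate}
 \item[(L1)] To each block of $\bG^F$ corresponds a quasi-isolated block of
 $\bL^F$, for some $F$-stable Levi subgroup $\bL$. The two blocks have the same
 character heights, and isomorphic defect groups and fusion systems \cite{BR},
 \cite[Thm~7.7]{BDR}. If the defect groups of one are abelian modulo
 $\bZ(\bG^F)$, so are those of the other \cite[Thm~1.3]{KM13}.
 \item[(L2)] If $(u,e)$ is a subsection of a block with label $s$, and
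 $\bC_\bG(u)$ is connected, then the label of $e$ has the same order as $s$
 \cite[Thm~3.2]{BM}.
 \item[(L3)] The blocks of $[\bG,\bG]^F$ covered by a quasi-isolated block are
 quasi-isolated. If $\bG$ is simple and simply connected and $\bG^F$ has
 exceptional type, then the label of a quasi-isolated block has order at
 most~$6$ \cite{Bo}.
\end{enumerate}

\begin{lem}\label{roots}
 Let $\bH$ be simple and simply connected over $\FF_q$, with
 $p^2\mid q^{p-1}-1$ and $p^2\nmid|\bZ(\bH)|$. Let $c$ be a block of $H=\bH^F$
 with a defect group $Y$ such that $[Y,Y]\le\bZ(H)$, and let $u\in Y$ have
 order $p$. If $H$ has exceptional type, assume that $c$ is quasi-isolated and
 that $\bC_\bH(u)$ is not of type $A_8$. Then $u=zv^p$ for some $z\in\bZ(H)_p$
 and $v\in Y$.
\end{lem}

\begin{proof}
The group $\bM=\bC_\bH(u)$ is connected, by Steinberg's theorem. Since $Y$ is
abelian modulo $\bZ(H)$, its normaliser controls fusion in $c$. So $u$ is fully
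centralised, and there is a $c$-subsection $(u,e)$ such that $e$ has defect
group $\bC_Y(u)$. In particular $\bS^F_p\le Y$, where $\bS=\bZ^\circ(\bM)$.

On the cocharacter lattice of an $F$-stable maximal torus of $\bM$, write
$F=q\phi$ with $\phi$ of finite order. As $\phi$ normalises
$\langle u\rangle$, its $p$-part $\phi_p$ fixes $u$. Unless $p=3$ and
$H=\tw3D_4(q)$, the element $\phi_p$ lies in the Weyl group of $\bH$. It then
lies in that of $\bM$, and so acts trivially on $\bS$. It also acts trivially
if $\dim\bS\le1$.

\smallskip
(i) Suppose that $\bM$ is a Levi subgroup and that $\phi_p$ is trivial on
$\bS$. We have $\bS^F_p\cong\Lambda/(q\phi-1)\Lambda$, where $\Lambda$ is the
cocharacter lattice of $\bS$ tensored with $\ZZ_p$. Let $\zeta\in\ZZ_p$ be the
root of unity with $q\zeta\equiv1\pmod p$. As $\phi$ has $p'$-order on
$\Lambda$, its $\zeta$-eigenspace has a complement on which $q\phi-1$ is
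invertible. So $\bS^F_p$ is a direct power of $\ZZ_p/(q\zeta-1)$, a cyclic
group of order $(q^{p-1}-1)_p\ge p^2$.

Since $\bZ(\bM)=\bZ(\bH)\bS$ and $|\bZ(\bH)_p|\le p$, the group $\bZ(\bM)_p$ is
$\bS_p$ or $\bZ(\bH)_p\times\bS_p$. Hence $u\in\bZ(H)_p\,\Omega_1(\bS^F_p)$,
and we are done.

\smallskip
(ii) Otherwise, either $H=\tw3D_4(q)$, $p=3$ and $\bM$ has type $A_2$, or the
diagram of $\bM$ arises from the extended diagram of $\bH$ by deleting a node
with coefficient $p$ (see \cite[\S\S4.7, 4.8]{GLS}). Apart from $A_8$, the
latter possibilities are
$$A_2<G_2,\quad A_2^2<F_4,\quad A_2^3<E_6,\quad A_2A_5<E_7,\quad A_2E_6<E_8$$
for $p=3$, and $A_4^2<E_8$ for $p=5$. In all these cases $u$ generates the
centre of a component $\SL_p$ of $\bM$. (In $E_6$, the centres of the three
components are the three subgroups of order $3$ in $\bZ(\bM)$ other than
$\bZ(\bH)$.) This component is $F$-stable, except that $F$ may interchange the
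two components $A_4$. So $\bM^F$ has a normal subgroup $K\cong\SL_p(\eps Q)$
with centre $\langle u\rangle$, where $Q\in\{q,q^2\}$. Then $p\mid Q-\eps$, and
hence $p^2\mid Q-\eps$.

The group $Y\cap K$ is a defect group of a block of $K$ covered by $e$. By (L2)
and (L3), that block is covered by a block of $\GL_p(\eps Q)$ whose label $s$
has order divisible only by primes in $\{2,3,5\}\smallsetminus\{p\}$. The group
of units modulo this order is a $p'$-group, so the degrees $d_i$ in (FS) are
prime to $p$. Therefore the Sylow $p$-subgroup of the diagonal torus of $C(s)$
is homocyclic of exponent $(Q-\eps)_p$, and the determinant maps it onto a
cyclic group of that order. The kernel is again homocyclic of that exponent. It
contains $u$, and a conjugate of it lies in $Y\cap K$. So $u$ is a $p$th power
in $Y$.
\end{proof}

\begin{prop}\label{exc}
 Let $\bG$ be simple and simply connected, with $\bG^F$ of exceptional type and
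 $p^2\mid q^{p-1}-1$. Let $S$ be a central quotient of $\bG^F$ with
 $p\nmid|\bZ(S)|$. Let $b$ be a block of $S$ with abelian defect group $R$, and
 $X$ a subgroup of its inertial quotient. If $V=[R,X]$ is elementary abelian,
 then $|V|\le p$.
\end{prop}

\begin{proof}
Let $\hat b$ be the block of $\bG^F$ dominating $b$, with defect group $\hat R$
over $R$. Lift $X$ to a $p'$-group of automorphisms of $\hat R$ in the fusion
system of $\hat b$, and put $\hat V=[\hat R,X]$. Since $[\hat R,\hat R]$ lies
in $\bZ(\bG^F)_p$, which has order at most $p$, the $p$th power map is an
endomorphism of $\hat R$. It maps $\hat V=[\hat V,X]$ equivariantly into
$\bZ(\bG^F)$, so it is trivial on $\hat V$. As
$\hat R=\hat V\bC_{\hat R}(X)$, the group $X$ fixes every $p$th power in
$\hat R$.

Suppose that $|V|\ge p^2$, and choose $u\in\hat V$ not fixed by $X$. We may
assume that $\bC_\bG(u)$ is not of type $A_8$. Otherwise $\bG=E_8$, $p=3$, and
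all non-trivial elements of $V$ have centraliser $\SL_9/\mu_3$. Their Brauer
character value on the Lie algebra is then $80-84=-4$, so a subgroup of order
$9$ has a centraliser of dimension $(248-32)/9=24$. But an element of order $3$
in $\SL_9/\mu_3$ lifts to a matrix with at most three eigenvalues, and so has a
centraliser of dimension at least $26$.

By (L1), we may now regard $\hat R$ as a defect group of a quasi-isolated block
of $\bL^F$, abelian modulo $\bZ(\bG^F)$, with $X$ induced by elements of
$\bL^F$. Then $\hat V$ lies in $[\bL,\bL]^F=H_1\times\dots\times H_k$. Each
$H_i$ comes from a simple, simply connected group over an extension of $\FF_q$,
with centre of order not divisible by $p^2$. By (L3), $\hat R\cap[\bL,\bL]^F$
is a product of defect groups of quasi-isolated blocks of the $H_i$.
Lemma~\ref{roots}, applied in each factor, gives $u=zv^p$ with
$z\in\bZ(\bL^F)$ and $v\in\hat R$. So $X$ fixes $u$, a contradiction.
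\end{proof}

\subsection{Proof of Theorem C}
Suppose that $D$ is not abelian. Let $b$ be the block of $S$ covered by $B$. It
has the abelian defect group $R=D\cap S$.

\smallskip
(i) \emph{The direct factor.}
As $G/S$ is solvable and $G=\bO^{p'}(G)$, there is a normal subgroup
$N\ge S\bZ(G)$ of index $p$. The block $b_N$ of $N$ covered by $B$ has the
abelian defect group $P=D\cap N$. All degrees in $B$ have $p$-part
$|G:D|_p=|N:P|_p$, so $G$ fixes every character of $b_N$. The blocks $B$ and
$b_N$ have the same idempotent, whose image under the Brauer homomorphism at
$D$ is non-zero. So $D$ stabilises a maximal $b_N$-Brauer pair $(P,e)$.

Thus $\bN_G(P,e)$ induces on $P$ a group $E\rtimes\langle x\rangle$, where $E$
is the inertial quotient of $b_N$ and $x$, of order $p$, is induced by $D$. By
Lemma~\ref{columns}(b) its orbits have $p'$-length, so Lemma~\ref{factor}
applies with $X=[E,x]$. Since $[P,x]\le[D,D]\le R$, the group $X$ centralises
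$P/R$, and so acts faithfully on $R$. Hence
\begin{equation}\label{V}
 V=[R,X]\text{ is an elementary abelian direct factor of }R,\text{ and }
 |V|\ge p^2.
\end{equation}

Since $p$ divides $|\Out(S)|$, the group $S$ is of Lie type. It is not an
exceptional cover. Indeed, the groups with an exceptional multiplier and an
outer automorphism of odd prime order are $\PSL_3(4)$, $\PSU_6(2)$,
$\Omega_8^+(2)$, $\tw2B_2(8)$ and $\tw2E_6(2)$. In each case the automorphism
acts fixed point freely on the exceptional part of the multiplier
\cite[\S6.3]{GLS}, whereas $\bZ(S)\le\bZ(G)$.

If $S$ has exceptional, Suzuki or Ree type, or type $A_1$, then the
$p$-elements of $\Out(S)$ generate a $p$-group. So $G/S$ is nilpotent, and
hence a $p$-group. In this case $N=SP$ and $\bC_N(R)=\bC_S(R)P$. Therefore the
Brauer pair $(R,f)\le(P,e)$ is also a maximal $b$-Brauer pair, and $E$ is
induced by $\bN_S(P,e)\le\bN_S(R,f)$. Thus for these types $X$ lies in the
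inertial quotient of $b$.

\smallskip
(ii) \emph{Defining characteristic.}
Here $R\ne1$ is a Sylow subgroup of $S$ \cite{Hu}. As it is abelian, $S$ is a
quotient of $\SL_2(q)$, and $G$ induces a field automorphism of order $p$. The
characters in $B$ have $p'$-degree, so they restrict irreducibly to $S$. Hence
$G$ fixes all ordinary and Brauer characters of $b$. But the two blocks of
positive defect of $\SL_2(q)$ contain the natural module and its symmetric
square respectively, and a non-trivial field automorphism fixes neither. So $p$
is not the defining characteristic.

\smallskip
(iii) \emph{Suzuki and Ree groups, and $\tw3D_4(q)$ with $p=3$.}
These groups have $p$-rank at most $2$, so $R=V$ has order $p^2$. The group
$X\langle x\rangle$ is generated by elements acting as transvections on $R$,
and has no non-trivial fixed point. So it induces $\SL_2(p)$. As it has a
normal $p$-complement, $p=3$ and $X\cong Q_8$. Thus $S$ is $\tw2F_4(2^k)$ with
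$k$ an odd multiple of $3$, or $\tw3D_4(q)$.

In $\tw2F_4(2^k)$, every element of order $3$ has centraliser $\SU_3(2^k)$
\cite{Sh}. So $\bC_S(R)$ is a torus $C_{2^k+1}\times C_{2^k+1}$. As
$9\mid2^k+1$, this contradicts $R=\bO_3(\bC_S(R))$.

In $\tw3D_4(q)$, the group $X$ is transitive on the eight non-trivial
characters of $R$. So each occurs once in the natural module of the algebraic
group, and the centraliser of $R$ is a maximal torus $\bT$ with $\bT^F_3=R$. By
the list of maximal tori in \cite[\S1]{DM}, $\bT^F$ has the odd order
$(q^2\pm q+1)^2$. The Weyl group of $\bT$ has only one element inverting $R$,
so the involution of $X$ inverts $\bT$. It fixes the block $f$ of $\bT^F$,
which is therefore principal. Then $b$ is principal, by Brauer's third main
theorem. This is impossible, since $|S|_3>9$.

\smallskip
From now on $S$ is a central quotient of $\bG^F$, with $\bG$ simple and simply
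connected and $F$ a Frobenius endomorphism over $\FF_q$.

\smallskip
(iv) \emph{The case $p^2\mid q^{p-1}-1$.}
In type $A$, the group $X$ is induced by $[G,G]$, hence by inner-diagonal
automorphisms. So \eqref{V} contradicts Proposition~\ref{typeA}(b). In the
other classical types, every element of order $p$ in $R$ is a $p$th power in
$R$ by Lemma~\ref{roots}, again contradicting \eqref{V}. In the exceptional
types, \eqref{V} contradicts Proposition~\ref{exc}.

\smallskip
(v) \emph{The case $p^2\nmid q^{p-1}-1$.}
Now $q$ is not a $p$th power. As $p$ divides $|\Out(S)|$, three possibilities
remain.

First let $S$ have type $D_4(q)$, with $p=3$. Then $N$ induces inner-diagonal
automorphisms and $D$ induces triality modulo these. By
Lemma~\ref{columns}(b), triality fixes the $\bG$-class of every element of $R$.
Write the natural module as $U_0\perp U_1\perp\dots\perp U_k$, where $U_0$ is
the fixed space of $R$ and each other $U_i$ is the sum of the irreducible
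$R$-submodules with a given kernel. The group $R$ acts cyclically on each
$U_i$, so $k\ge2$. An isometry that agrees on $U_i$ with an element of $R$ and
is trivial on $U_i^\perp$ gives an element of $\bO_3(\bC_S(R))=R$. Hence $R$
has elements of order $3$ with commutator spaces $U_1$, $U_2$ and
$U_1\perp U_2$. One of these even-dimensional spaces has dimension $2$ or $8$.
But there are three $\bG$-classes of such elements, and triality permutes them
cyclically.

Next let $S/\bZ(S)=\PSL_m(\eps q)$, with $p\mid m$ and $(q-\eps)_p=p$. Then
$|G:S|=p$. Since $\bZ(S)$ is a $p'$-group, $G$ is determined by $S$ and its
image in $\Out(S)$. So $G$ is a central quotient of the group of elements of
$\GL_m(\eps q)$ whose determinant has order dividing $p$. That subgroup has
$p'$-index. Proposition~\ref{typeA}(a) now shows that either $D$ is abelian or
$B$ has characters of different heights.

Finally let $S=E_6(\eps q)$, with $p=(q-\eps)_3=3$. Then $G$ is the finite
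group of adjoint type. By (L1) and the hypothesis on smaller groups, $B$ is
quasi-isolated. It is not unipotent, since a unipotent block of a finite
reductive group with non-abelian defect groups has characters of different
heights \cite[Thm~2.17]{KM17}. So its label $s$ is an involution with
centraliser of type $A_5(\eps q)A_1(q)$. The characters in $\cE(G,s)$ restrict
irreducibly to $S$, and their restrictions lie in a single block
\cite[Prop.~4.3 and Table~3]{KM13}. Hence $\cE(G,s)\subseteq\Irr(B)$. The
unipotent character of $A_5(\eps q)$ labelled by $(4,2)$ has degree divisible
by $3$. So, by Jordan decomposition, $B$ has characters of different heights.
This last contradiction proves Theorem~C. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem A}\label{sec:A}

Let $B$ be a block of $G$ with non-abelian defect group $D$ whose characters
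all have height zero. Put $Z=\bO_{p'}(\bZ(G))$, and choose $G$ to minimise
first $|G:Z|$ and then $|G|$.

\step{Step 1.} \emph{$B$ is quasi-primitive.}
\smallskip

The Fong--Reynolds correspondence \cite[Thm~9.14]{N} preserves defect groups
and heights, and the stabiliser of a block of a normal subgroup contains $Z$.

\step{Step 2.} \emph{If $N$ is a proper normal subgroup, then $D\cap N$ is
abelian. Hence $D\not\le N$, and $G=\bO^{p'}(G)$.}
\smallskip

This follows from Theorem~\ref{cliff}(a),(b) and minimality.

\step{Step 3.} \emph{If $N\nor G$ and $N\not\le Z$, then $[D,D]\le N$. In
particular $\bO_{p'}(G)=Z$.}
\smallskip

We have $|G:NZ|<|G:Z|$. Proposition~\ref{quot}, applied to $NZ$, and minimality
give $[D,D]\le NZ$. Now use that $NZ/N$ is a $p'$-group.

\step{Step 4.} \emph{$\bZ(G)=Z$.}
\smallskip

Suppose that $U\le\bZ(G)$ has order $p$. Then $U=[D,D]$ by Step~3. A faithful
linear character of $U$ lies under some character of $B$, so it extends to $D$
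by Theorem~\ref{cliff}(b). This is impossible.

\step{Step 5.} \emph{$G$ has a component $S$. If $S=S_1,\dots,S_n$ are its
conjugates and $M=ZS_1\cdots S_n$, then the block of $M$ covered by $B$ is not
nilpotent.}
\smallskip

Put $Q=\bO_p(G)$. If there are no components, then $\bC_G(Q)\le Q\times Z$. By
\cite[Cor.~9.21]{N}, $\Irr(B)=\Irr(G|\lambda)$ for some $\lambda\in\Irr(Z)$.
So $D$ is a Sylow subgroup by Theorem~\ref{cliff}(a), and it is abelian by
Theorem~\ref{inputs}(b). This proves the first assertion. The second follows
from Theorem~\ref{cliff}(c) and minimality, since $|D\cap M|<|M:Z|$.

\step{Step 6.} \emph{$Q=1$ and $M=\bF^*(G)$. Thus $(*)$ holds.}
\smallskip

Suppose that $Q\ne1$, so that $[D,D]\le Q$. Blocks with central defect groups
are nilpotent, so $D\cap S_i\not\le\bZ(M)$ for all $i$ by Step~5. Since
$[D,D\cap S_i]\le Q\cap M\le\bZ(M)$, the group $D$ normalises every $S_i$. By
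Step~2, $S\nor G$. Step~3 now gives $1\ne[D,D]\le Q\cap S=\bZ(S)_p$. Either
$\bZ(S)_p$ is cyclic, or $S/\bZ(S)=\PSU_4(3)$ and $\Out(S)$ is a $2$-group. In
both cases $G=\bO^{p'}(G)$ centralises $\Omega_1(\bZ(S)_p)$, against Step~4.

Hence $Q=1$ and $\bF(G)=\bZ(M)=Z$. If $\bC_G(M)>Z$, then Step~3 gives
$[D,D]\le M\cap\bC_G(M)=Z$, which is false. So $M=\bF^*(G)$.

\step{Final Step.}
If $n>1$, then $M<G$, and Steps~2 and~5 contradict Theorem~B. So $n=1$. By
Theorem~\ref{inputs}(a), $S<G$. Steps~2 and~3 and the minimality of $G$ supply
the hypotheses of Theorem~C. Hence $D$ is abelian, a contradiction. \qed

\medskip
We end with two remarks. First, the argument does not cover $p=2$: both
Lemma~\ref{columns}(c) and Proposition~\ref{quot} already use that $p$ is odd.
Secondly, we have not reproved the three-orbit theorem \cite[Thm~B]{MNST},
which is of interest in its own right. We have only shown that Theorem~A does
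not require it.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{GLPST}

\bibitem[BE]{BE} H. I. Blau and H. Ellers, Brauer's height zero conjecture for
central quotients of special linear and special unitary groups.
\emph{J. Algebra} 212 (1999), 591--612.

\bibitem[Bo]{Bo} C. Bonnaf\'e, Quasi-isolated elements in reductive groups.
\emph{Comm. Algebra} 33 (2005), 2315--2337.

\bibitem[BDR]{BDR} C. Bonnaf\'e, J.-F. Dat and R. Rouquier, Derived categories
and Deligne--Lusztig varieties II. \emph{Ann. of Math.} 185 (2017), 609--670.

\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, Cat\'egories d\'eriv\'ees et
vari\'et\'es de Deligne--Lusztig. \emph{Publ. Math. IH\'ES} 97 (2003), 1--59.

\bibitem[Br]{Br} R. Brauer, Number theoretical investigations on groups of
finite order. In: \emph{Proc. Internat. Symp. Algebraic Number Theory (Tokyo
and Nikko, 1955)}, Tokyo, 1956, 55--62.

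\bibitem[BM]{BM} M. Brou\'e and J. Michel, Blocs et s\'eries de Lusztig dans un
groupe r\'eductif fini. \emph{J. reine angew. Math.} 395 (1989), 56--67.

\bibitem[BP]{BP} M. Brou\'e and L. Puig, A Frobenius theorem for blocks.
\emph{Invent. Math.} 56 (1980), 117--128.

\bibitem[Da]{Da} E. C. Dade, Block extensions. \emph{Illinois J. Math.} 17
(1973), 198--272.

\bibitem[DM]{DM} D. I. Deriziotis and G. O. Michler, Character table and blocks
of finite simple triality groups $\tw3D_4(q)$. \emph{Trans. Amer. Math. Soc.}
303 (1987), 39--70.

\bibitem[FS]{FS} P. Fong and B. Srinivasan, The blocks of finite general linear
and unitary groups. \emph{Invent. Math.} 69 (1982), 109--153.

\bibitem[GLPST]{GLPST} M. Giudici, M. W. Liebeck, C. E. Praeger, J. Saxl and
P. H. Tiep, Arithmetic results on orbits of linear groups.
\emph{Trans. Amer. Math. Soc.} 368 (2016), 2415--2467.

\bibitem[GW]{GW} D. Gluck and T. R. Wolf, Brauer's height conjecture for
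$p$-solvable groups. \emph{Trans. Amer. Math. Soc.} 282 (1984), 137--152.

\bibitem[GLS]{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The
Classification of the Finite Simple Groups, Number~3}. Amer. Math. Soc., 1998.

\bibitem[Hu]{Hu} J. E. Humphreys, Defect groups for finite groups of Lie type.
\emph{Math. Z.} 119 (1971), 149--152.

\bibitem[Is]{Is} I. M. Isaacs, \emph{Character Theory of Finite Groups}.
Academic Press, 1976.

\bibitem[KM13]{KM13} R. Kessar and G. Malle, Quasi-isolated blocks and Brauer's
height zero conjecture. \emph{Ann. of Math.} 178 (2013), 321--384.

\bibitem[KM17]{KM17} R. Kessar and G. Malle, Brauer's height zero conjecture
for quasi-simple groups. \emph{J. Algebra} 475 (2017), 43--60. Numbering as in
arXiv:1510.07907.

\bibitem[Ku]{Ku} B. K\"ulshammer, Morita equivalent blocks in Clifford theory
of finite groups. \emph{Ast\'erisque} 181--182 (1990), 209--215.

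\bibitem[KP]{KP} B. K\"ulshammer and L. Puig, Extensions of nilpotent blocks.
\emph{Invent. Math.} 102 (1990), 17--71.

\bibitem[L]{L} M. Linckelmann, \emph{The Block Theory of Finite Group Algebras
I, II}. Cambridge Univ. Press, 2018.

\bibitem[MNST]{MNST} G. Malle, G. Navarro, A. A. Schaeffer Fry and P. H. Tiep,
Brauer's Height Zero Conjecture. \emph{Ann. of Math.} 200 (2024), 557--608.

\bibitem[Mu94]{Mu94} M. Murai, Block induction, normal subgroups and characters
of height zero. \emph{Osaka J. Math.} 31 (1994), 9--25.

\bibitem[Mu96]{Mu96} M. Murai, Normal subgroups and heights of characters.
\emph{J. Math. Kyoto Univ.} 36 (1996), 31--43.

\bibitem[Mu12]{Mu12} M. Murai, On Brauer's height zero conjecture.
\emph{Proc. Japan Acad. Ser. A} 88 (2012), 38--40.

\bibitem[Mu13]{Mu13} M. Murai, On blocks of normal subgroups of finite groups.
\emph{Osaka J. Math.} 50 (2013), 1007--1020.

\bibitem[N]{N} G. Navarro, \emph{Characters and Blocks of Finite Groups}.
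Cambridge Univ. Press, 1998.

\bibitem[NS]{NS} G. Navarro and B. Sp\"ath, On Brauer's height zero conjecture.
\emph{J. Eur. Math. Soc.} 16 (2014), 695--747.

\bibitem[NT]{NT} G. Navarro and P. H. Tiep, Characters of relative $p'$-degree
over normal subgroups. \emph{Ann. of Math.} 178 (2013), 1135--1171.

\bibitem[Ri]{Ri} N. Rizo, $p$-blocks relative to a character of a normal
subgroup. \emph{J. Algebra} 514 (2018), 254--272.

\bibitem[Ru]{Ru} L. Ruhstorfer, The Alperin--McKay and Brauer's height zero
conjecture for the prime~2. \emph{Ann. of Math.} 201 (2025), 379--457.

\bibitem[Sa]{Sa} B. Sambale, \emph{Blocks of Finite Groups and Their
Invariants}. Lecture Notes in Math. 2127, Springer, 2014.

\bibitem[Sh]{Sh} K. Shinoda, The conjugacy classes of the finite Ree groups of
type $(F_4)$. \emph{J. Fac. Sci. Univ. Tokyo} 22 (1975), 1--15.

\end{thebibliography}

\end{document}
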